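\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Prob}{Prob}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\title{Pole placement and linear sections in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nondegenerate linear control system with $m$ inputs, $p$ outputs and $mp$ states can be given any characteristic polynomial by a complex static output feedback. We compute such a feedback to accuracy $\eps$, deterministically, in time polynomial in the input length, in $\log(1/\eps)$, and in the logarithm of the inverse distance to the degenerate systems. An integral-geometric estimate bounds this logarithm for a small random perturbation of any system. Moreover, in every linear space of complex $a\times b$ matrices of dimension larger than $(a-r)(b-r)$ we find in polynomial time a matrix that is exponentially close to rank $r$. Both results follow from a general one: for every polynomial map $f:\C^n\to\C^n$, a point with $\|f(x)\|\le\eps(1+\|x\|)$ can be computed in polynomial time.
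\end{abstract}
\maketitle

\section{Introduction}
A \emph{plant} is a triple $(A,B,C)$ of matrices of sizes $n\times n$, $n\times m$ and $p\times n$. It describes the control system $\dot x=Ax+Bu$, $y=Cx$. Under the static output feedback $u=Ky$ the characteristic polynomial of the system becomes
$$\chi_K(s)=\det(sI-A-BKC).$$
The \emph{pole placement problem} asks for a gain $K$ such that $\chi_K$ is a prescribed monic polynomial of degree $n$.

Counting parameters shows that in general one needs $n\le mp$. For generic real plants with $n<mp$ a real gain exists \cite{Wang}, and there is an elementary construction \cite{RSW}. In the critical case $n=mp$ a real gain need not exist \cite{EG}. However, Brockett and Byrnes \cite{BB} identified the problem with a linear section of a Grassmannian. They showed that for a nondegenerate plant it has
$$d(m,p)=(mp)!\prod_{j=0}^{p-1}\frac{j!}{(m+j)!}$$
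complex solutions, counted with multiplicity. Their proof gives no efficient way of finding one.

Rosenthal and Willems \cite{RW} list the lack of good algorithms, in cases where a feedback is known to exist, among the open problems of the area. Pieri homotopies \cite{HSS,HV} compute all $d(m,p)$ solutions, but we know of no polynomial bound on the cost of even one of their paths. For $m=p$ the number of solutions is $\exp(\Theta(n\log n))$, which rules out methods that represent all of them. For arbitrary plants and real gains, pole placement and stabilization are NP-hard \cite{Fu,Lof}.

In this article we show that one complex solution of the critical problem can be approximated in polynomial time.

The same question arises whenever the projective dimension theorem guarantees a solution. For example, a linear space $U$ of complex $a\times b$ matrices with $\dim U>(a-r)(b-r)$ contains a nonzero matrix of rank at most $r$. In quantum information this is the sharp bound on the dimension of highly entangled subspaces \cite{CMW}. Without an assumption on $\dim U$, detecting such a matrix is NP-hard \cite{BFS}. Johnston, Lovitz and Vijayaraghavan \cite[Problem 1]{JLV} pose the general problem of computing a point on a linear section of a conic variety. For equations of fixed degree they solve it in polynomial time when $U$ is generic, possibly with planted points, and $\dim U$ is sufficiently far below the codimension of the variety. Above the codimension their guarantee does not apply, and the bounds for algebraic methods are exponential in general \cite{FSS}. We treat this whole range, for every $U$.

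\subsection{A possible approach}
One could homogenize the equations and use the algorithms for Smale's 17th problem \cite{BP,BC,Lai,BCL}. These run in average polynomial time for unitarily invariant distributions of systems. Our systems are far from typical for such distributions. The coefficient of $s^{n-j}$ in $\chi_K$ is a linear combination of minors of $K$ of order at most $j$. Hence, for $m,p\ge2$, every rank-one matrix with $\tr(CBK)=0$ is a zero at infinity. The homogenized system thus has infinitely many zeros that are easy to find and place no poles.

In affine terms, a small residual of a homogenized system of degree $d$ only means $\|f(x)\|\le\eps(1+\|x\|)^d$. We need the exponent $1$ in place of $d$.

\subsection{Our approach and the model of computation}
We use the complex curve $t\,f(x)=f(x_0)$ of the global Newton method \cite{HS}. We advance on it by Taylor series of high order, as is common in path tracking; see, e.g., \cite{TVV}. However, we do not prescribe a path. Each step goes where a certain potential is largest. The potential combines the Jacobian determinant with the Taylor coefficients of the curve. It has two properties: the Jacobian cannot become small while the potential grows, and any Taylor coefficient that limits the step size forces the potential to grow by a constant factor.

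We work in the Turing model, and \emph{rational} means defined over $\mathbb Q(\mathrm i)$. A polynomial map has \emph{size at most $L$} if its degree and its numbers of variables and components are at most $L$, and if, after multiplication by a positive integer at most $2^L$, its coefficients are Gaussian integers whose moduli sum to at most $2^L$. The map is given by $L$ and by a subroutine that evaluates it exactly at rational points, in time polynomial in $L$ and the bit length of the point. In particular, determinants are allowed, although they have exponentially many monomials. Derivatives and restrictions to polynomial curves are obtained by interpolation. Throughout, $\eps\in(0,1]$ is a power of two.

\subsection{Main results}
Let $g:\C^n\to\C^c$ be a polynomial map, and let $x_0$ be a rational zero of $g$ at which $\dd g$ has rank $c$. We denote by $X$ the irreducible component of $\{g=0\}$ through $x_0$. It has dimension $n-c$. The set $\{g=0\}$ may have other components of any dimension. For $c=0$ we take $X=\C^n$ and any rational $x_0$.

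\begin{thm}[Small values of polynomial maps]\label{main1}
Let $g$ and $f:\C^n\to\C^{n-c}$ have size at most $L$, and let $x_0$ have bit length at most $L$.
\begin{enumerate}
\item In deterministic time polynomial in $L$ and $\log(1/\eps)$ one can compute a rational point $x'$ for which there is $x\in X$ with $\|x-x'\|\le\eps$, $\|f(x)-f(x')\|\le\eps$ and
$$\|f(x)\|\le\eps\,(1+\|x\|).$$
\item Suppose that $\dd(g,f)(x_0)$ is invertible, and let $e\ge1$ be an integer. Then the last bound can be replaced by $\eps(1+\|x\|)^{1/e}$, in time polynomial in $L$, $e$ and $\log(1/\eps)$.
\end{enumerate}
\end{thm}

Part (1) assumes neither genericity nor good conditioning. The exponent cannot be lowered to $0$, even for automorphisms. Indeed, for $f=(x_1-2,\,x_2-x_1^2,\dots,x_n-x_{n-1}^2)$ every point with $\|f(x)\|\le1/10$ has exponentially many digits.

To state the result on pole placement, let $W=\binom{W_1}{W_2}$ be a $(p+m)\times p$ matrix with $W_1$ square, and put
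\begin{equation}\label{chiW}
\chi_W(s)=\det\begin{pmatrix}sI-A&-BW_2\\-C&W_1\end{pmatrix}.
\end{equation}
For $W=\binom IK$ this is $\chi_K$. Following \cite{BB}, we call the plant \emph{degenerate} if $\chi_W\equiv0$ for some $W$ of rank $p$. Let $\Sigma$ be the set of degenerate complex plants, and put
$$\eta=\min\{1,\ \dist((A,B,C),\Sigma)\}.$$

\begin{thm}[Pole placement in the critical dimension]\label{main2}
Let $n=mp$.
\begin{enumerate}
\item There is a deterministic algorithm that, given a nondegenerate rational plant, a rational monic polynomial $\varphi$ of degree $n$, and $\eps$, computes a rational gain $K\in\C^{m\times p}$ with $\|\chi_K-\varphi\|\le\eps$. Its running time is polynomial in the input length, $\log(1/\eps)$ and $\log(1/\eta)$. It does not need to know $\eta$.
\item Take any plant and add to its entries independent real random variables, uniform on $[-\sigma,\sigma]$, where $0<\sigma\le1$. Then, for an absolute constant $c_0$ and all $\tau>0$,
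$$\Prob\{\eta\le\tau\}\le(2n)^{c_0n^2}\,\tau/\sigma .$$
\end{enumerate}
\end{thm}

By (2), with probability at least $1-\delta$ we have $\log(1/\eta)\le c_0n^2\log(2n)+\log\frac1{\sigma\delta}$. Since $\eta$ is $1$-Lipschitz, rounding the plant to polynomially many digits then changes $\eta$ by at most a factor of two. On this event the algorithm runs in polynomial time for all targets $\varphi$.

\begin{thm}[Linear sections]\label{main3}
Let $g$ and $x_0$ be as in Theorem \ref{main1}, with the components of $g$ homogeneous. Let $U\subset\C^n$ be any rational linear subspace with $\dim U>c$. One can compute a nonzero rational $u\in U$ with
$$\dist(u,X)\le\eps\|u\|$$
in deterministic time polynomial in $L$, the bit length of a basis of $U$, and $\log(1/\eps)$.
\end{thm}

\begin{cor}[Matrices of low rank]\label{lowrank}
Let $1\le r<\min\{a,b\}$, and let $U$ be a rational linear space of complex $a\times b$ matrices with $\dim U>(a-r)(b-r)$. A nonzero $u\in U$ with $\sigma_{r+1}(u)\le\eps\|u\|$ can be computed in deterministic time polynomial in the input length and $\log(1/\eps)$. The same holds for spaces of complex symmetric $a\times a$ matrices of dimension larger than $\binom{a-r+1}2$.
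\end{cor}

Here $r$ is part of the input. The thresholds are sharp, because a generic space of smaller dimension contains no nonzero matrix of rank at most $r$. Finally, we treat Schubert's problem of planes meeting given planes, without assuming general position.

\begin{prop}[Planes meeting given planes]\label{schubert}
Given any $mp$ rational $m$-dimensional subspaces of $\C^{m+p}$, one can compute a $p$-dimensional subspace whose smallest principal angle with each of them has sine at most $\eps$. The algorithm is deterministic and runs in time polynomial in the input length and $\log(1/\eps)$.
\end{prop}

Our solutions are complex, also when the data are real. Accuracy is measured by the residual; the distance to an exact gain is discussed at the end of Section \ref{sec:poles}. The polynomials bounding the running times have large degree, and we have not tried to optimize them.

\subsection{Notation}
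Vectors, plants, gains and elements of $U$ carry the Euclidean norm of their entries. Polynomials in $s$ carry that of their coefficients. For derivatives and other linear maps $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ the Frobenius norm. Singular values are written $\sigma_1\ge\sigma_2\ge\cdots$, and $\vol W=\det(W^*W)^{1/2}$. A power of two may have a negative exponent.

\subsection{Organization of the article}
Section \ref{sec:branches} contains estimates for the local branches of a curve. In Section \ref{sec:escape} we follow a curve to infinity and prove Theorem \ref{main1}. Theorem \ref{main2} is proved in Section \ref{sec:poles}, and the results on linear sections in Section \ref{sec:sections}.

\section{Estimates for the branches of a curve}\label{sec:branches}
Let $G:\C\times\C^n\to\C^n$ be a polynomial map of size at most $L$. We write $z=(t,x)$, $J=\partial_xG$ and $\Delta=\det J$. Fix a power of two $R\ge2$. Let $M=2^\mu\ge2^{10}R$, with $\mu$ an integer, be a common bound for
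$$\|G\|,\quad\|\dd G\|,\quad\|\dd^2G\|,\quad\|\adj J\|,\quad|\Delta|,\quad\|\dd\Delta\|$$
on the ball $\|z\|\le8R$. Such a bound with $\mu=O(L^2\log R)$ can be written down from $L$ and $R$. Put
$$\cD_\lambda=\{z:\ \|z\|\le\lambda R,\ |\Delta(z)|\ge1/(\lambda R)\}.$$
Since $\|\dd\Delta\|\le M$, for $\lambda\in\{1,\dots,5\}$ we have
\begin{equation}\label{nbhd}
\dist(z,\cD_\lambda)\le M^{-3}\quad\Longrightarrow\quad z\in\cD_{\lambda+1}.
\end{equation}
We begin with a standard form of the implicit function theorem.

\begin{lemma}\label{newton}
Let $z=(t,x)\in\cD_5$ and $\|G(z)-b\|\le M^{-7}$. There is exactly one point $z^b=(t,x')$ with $G(z^b)=b$ and $\|z^b-z\|\le M^{-4}$. It satisfies $\|z^b-z\|\le2M^2\|G(z)-b\|$. If $z$ depends holomorphically on a parameter, so does $z^b$.
\end{lemma}
\begin{proof}
We have $\|J(z)^{-1}\|\le5RM\le M^2$. On the ball $\|x'-x\|\le M^{-4}$ the map $x'\mapsto x'-J(z)^{-1}(G(t,x')-b)$ has derivative of norm at most $M^2\cdot M\cdot M^{-4}\le\frac12$. It moves the center by at most $M^2\|G(z)-b\|\le M^{-5}$. So it is a contraction of the ball into itself. Its fixed point is a uniform limit of iterates that are holomorphic in $z$.
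\end{proof}

If $\Delta(z)\ne0$, there is a unique holomorphic germ $z(s)=(t+s,x(s))$ with $z(0)=z$ and $G(z(s))=G(z)$. We define $a_j(z)\in\C^{n+2}$ by
$$\Big(z(s),\ \frac1{\Delta(z(s))}\Big)=\sum_{j\ge0}a_j(z)\,s^j .$$
The $a_j$ are holomorphic on $\{\Delta\neq0\}$, and
\begin{equation}\label{shift}
\frac{\dd}{\dd s}\,a_{j-1}(z(s))=j\,a_j(z(s)).
\end{equation}

\begin{lemma}\label{small}
For $z\in\cD_4$ we have $\|a_0(z)\|\le M$, and $\|a_j(z)\|\le M^{8j}$ for $j\ge1$.
\end{lemma}
\begin{proof}
The first bound is clear. For $|s|\le M^{-8}$, Lemma \ref{newton} applies to the point $(t+s,x)$ with $b=G(z)$. Thus $z(s)$ exists on this disc and $\|z(s)-z\|\le3M^{-5}$. By \eqref{nbhd} we have $z(s)\in\cD_5$, so $1/\Delta$ changes by at most $20R^2\cdot3M^{-4}\le\frac12$. The series therefore differs from its constant term by at most $1$ on the disc, and Cauchy's estimates give the claim.
\end{proof}

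At a rational $z\in\cD_4$ the vectors $a_0,\dots,a_j$ can be computed exactly, in time polynomial in $j$, $L$, $\mu$ and the bit length of $z$. Indeed, let $x_{<j}$ be the truncation of $x(s)$ below order $j$. The next coefficient is $-J(z)^{-1}$ times the coefficient of $s^j$ in $G(t+s,x_{<j}(s))$. The last coordinate is then found by inverting a power series. To bound the bit lengths, note that $\dd/\dd s$ acts as the derivation $\partial_t-\Delta^{-1}(\adj J\,\partial_tG)\cdot\partial_x$. Hence $j!\,a_j$ is a polynomial in $z$ and $1/\Delta$ of degree $O(jL^2)$, with a common denominator of $O(jL^2)$ bits. This bounds the denominators, and Lemma \ref{small} bounds the numerators.

The disc in the last proof is usually far too small. The next lemma shows that polynomially many Taylor coefficients certify a better one. Put $h=10\mu$. For $z\in\cD_1$ let $\rho=\rho(z)$ be the largest power of two such that
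\begin{equation}\label{rho}
\|a_j(z)\|\,\rho^j\le2R\qquad\text{for }0\le j\le h.
\end{equation}
The condition for $j=0$ holds on $\cD_1$. By Lemma \ref{small}, and because $\|a_1\|\ge1$, we have $M^{-8}\le\rho\le2R$.

\begin{lemma}\label{large}
Let $z\in\cD_1$. The germ $z(s)$ extends holomorphically to $|s|<\rho/4$, with values in $\cD_3$. Moreover, if $\|b-G(z)\|\le M^{-8}$, there is a holomorphic map $z^b(s)$ from this disc to $\cD_3\cap\{G=b\}$ with first coordinate $t+s$, such that $z^b(0)=z^b$ and $\|z^b(s)-z(s)\|\le M^{-5}$.
\end{lemma}
\begin{proof}
Write $\sum_{j\le h}a_j(z)s^j=(P(s),w(s))$, where $w$ is the last coordinate. By \eqref{rho}, both $\|P(s)\|$ and $|w(s)|$ are at most $3R$ for $|s|\le\rho/2$, and at most $5R/3$ for $|s|\le\rho/4$. The functions
$$G(P(s))-G(z)\qquad\text{and}\qquad w(s)\Delta(P(s))-1$$
vanish at $0$ to order larger than $h$, and they are bounded by $M^2$ for $|s|\le\rho/2$. By the Schwarz lemma they are bounded by $M^22^{-h}=M^{-8}$ for $|s|\le\rho/4$.

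On the smaller disc we therefore have $P(s)\in\cD_2$ and $\|G(P(s))-b\|\le2M^{-8}$. Lemma \ref{newton} gives the holomorphic map $z^b(s):=P(s)^b$. It is within $4M^{-6}$ of $P(s)$, so its values lie in $\cD_3$. For $b=G(z)$ it extends the germ $z(s)$. The two maps differ by at most $8M^{-6}\le M^{-5}$.
\end{proof}

\section{Small values of polynomial maps}\label{sec:escape}
The proof of Theorem \ref{main1} rests on the following proposition. We keep the notation of Section \ref{sec:branches}.

\begin{prop}[Following a curve to infinity]\label{escape}
Let $z_0$ be a rational point with $\|z_0\|\le R$ and $|\Delta(z_0)|\ge2/R$. Let $\Gamma$ be the connected component of $\{G=G(z_0),\ \Delta\ne0\}$ that contains $z_0$. One can compute a rational point within distance $\eps$ of a point $\hat z\in\Gamma\cap\cD_5$ with $\|\hat z\|\ge R/2$. The algorithm is deterministic and runs in time polynomial in $L$, $\log R$, $\log(1/\eps)$ and the bit length of $z_0$.
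\end{prop}

\subsection{The potential}
Put $k_0=8h\mu$, $q=h(2k_0+1)$ and $N=q(4k_0+1)$, and define
\begin{equation}\label{Phi}
\Phi(z)=|\Delta(z)|^{2N}\prod_{j=0}^{h-1}\ \prod_{k=-k_0}^{k_0}\big(4^k+\|a_j(z)\|^2\big).
\end{equation}
By Lemma \ref{small}, on $\cD_4$ each of the $q$ factors of the double product lies between $4^{-k_0}$ and $2\cdot4^{k_0}$. So the double product varies on $\cD_4$ by a factor of at most $2^N$. Also $M^{-1}\le|\Delta|\le M$ there. Hence, for $z,z'\in\cD_4$,
\begin{gather}
\Phi(z')\le M^{5N}\Phi(z),\label{range}\\
\Phi(z')\ge\Phi(z)\quad\Longrightarrow\quad|\Delta(z')|\ge|\Delta(z)|/\sqrt2.\label{barrier}
\end{gather}

\begin{lemma}\label{growth}
Let $z\in\cD_1$ and $T=3N\mu+15$. There is a $T$-th root of unity $\xi$ such that
$$\Phi\big(z(\rho\xi/8)\big)\ge(1+2^{-11})\,\Phi(z).$$
\end{lemma}
\begin{proof}
We have $\Phi=\|V\|^2$ for the holomorphic map
$$V=\Delta^N\bigotimes_{j,k}\,(2^k,a_j),$$
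with $j$ and $k$ as in \eqref{Phi}. This tensor is used only in the analysis. We first show that it has a large derivative along the branch $z(s)$.

Since $\rho$ is maximal, there is a least $j$ with $\|a_j(z)\|(2\rho)^j>2R$, and $1\le j\le h$. Define the integer $k$ by $2^k=2R(2\rho)^{1-j}$. From $M^{-8}\le2\rho\le M$ we get $|k|\le k_0$. By the choice of $j$,
$$\|a_{j-1}(z)\|\le2^k\qquad\text{and}\qquad\|a_j(z)\|>2^k/(2\rho).$$
Write $V(z(s))=v(s)\otimes\tilde v(s)$, where $v=(2^k,a_{j-1})$. At $s=0$ we have $v'=(0,ja_j)$ by \eqref{shift}, and $\|v\|^2\le2\cdot4^k$. The component $v'_\perp$ of $v'$ orthogonal to $v$ satisfies
$$\|v'_\perp\|^2\ge\|v'\|^2\Big(1-\frac{\|a_{j-1}\|^2}{\|v\|^2}\Big)\ge\tfrac12\|v'\|^2 .$$
Projecting the first tensor factor onto $v^\perp$ sends $(v\otimes\tilde v)'$ to $v'_\perp\otimes\tilde v$. Thus, at $s=0$,
\begin{equation}\label{speed}
\frac{\|(v\otimes\tilde v)'\|}{\|v\otimes\tilde v\|}\ge\frac{\|v'_\perp\|}{\|v\|}\ge\frac{\|a_j\|}{2^{k+1}}\ge\frac1{4\rho}.
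\end{equation}

Now put $F(\tau)=V(z(\rho\tau/8))/\|V(z)\|=\sum_lF_l\tau^l$. By Lemma \ref{large} and \eqref{range}, $F$ is holomorphic and bounded by $M^{3N}$ on $|\tau|<2$. So $\|F_l\|\le M^{3N}2^{-l}$. Moreover, $\|F_0\|=1$, and \eqref{speed} gives $\|F_1\|\ge2^{-5}$. By the choice of $T$ we have $\sum_{l\ge T}\|F_l\|\le2^{-14}$. The discrete Parseval identity yields
$$\frac1T\sum_{\xi^T=1}\|F(\xi)\|^2=\sum_{l=0}^{T-1}\Big\|\sum_{l'\equiv l\bmod T}F_{l'}\Big\|^2\ge(1-2^{-14})^2+(2^{-5}-2^{-14})^2 .$$
The right-hand side is larger than $1+2^{-11}$.
\end{proof}

\subsection{Proof of Proposition \ref{escape}}
Put $S=2^{15}N\mu$ and $\beta=\eps M^{-18h}/(SN)$. Starting with $z_0$, repeat the following as long as $\|z_i\|\le R$.
\begin{enumerate}
\item Compute $\rho=\rho(z_i)$.
\item For each $T$-th root of unity $\xi$, compute a rational point within distance $\beta$ of $z_i(\rho\xi/8)$.
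\item Let $z_{i+1}$ be one of these $T$ points at which $\Phi$ is largest.
\end{enumerate}
The output is the last point.

\emph{Cost of an iteration.} Suppose that $z_i\in\cD_1$. The map $\tau\mapsto z_i(\rho\tau/8)$ is holomorphic and bounded by $3R$ on $|\tau|<2$. So in step (2) it suffices to evaluate $O(\log(R/\beta))$ terms of its Taylor series at a rational approximation of $\xi$. We round the coordinates of the result to $O(\log(nR/\beta))$ bits, so that bit lengths do not accumulate. By \eqref{nbhd} the rounded points lie in $\cD_4$. The number $\rho$ and the values of $\Phi$ are computed exactly. All of this takes polynomial time.

\emph{Growth of the potential.} Let $y\in\cD_3$. The ball of radius $M^{-3}$ around $y$ lies in $\cD_4$. By Lemma \ref{small} and Cauchy's estimates, each $a_j$ with $j<h$ is $2M^{8h+3}$-Lipschitz on the ball of half that radius. The function $a\mapsto\log(4^k+\|a\|^2)$ is $2^{-k}$-Lipschitz, and $2^{-k}\le M^{8h}$. The function $\log|\Delta|$ is $4RM$-Lipschitz on the same ball. Altogether, $\log\Phi$ is $NM^{17h}$-Lipschitz there.

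The error in step (2) thus changes $\log\Phi$ by at most $M^{-h}\le2^{-13}$. With Lemma \ref{growth} we obtain
$$\Phi(z_{i+1})\ge(1+2^{-12})\,\Phi(z_i).$$
Inductively $\Phi(z_{i+1})\ge\Phi(z_0)$, and \eqref{barrier} gives $|\Delta(z_{i+1})|\ge1/R$. So either the algorithm stops, or $z_{i+1}\in\cD_1$ and the argument repeats. By \eqref{range} it stops after at most $2^{12}\cdot5N\mu<S$ iterations.

\emph{Closeness to $\Gamma$.} Let $b=G(z_0)$. Each iteration changes $G$ by at most $M\beta$, so $\|G(z_i)-b\|\le SM\beta\le\eps M^{-8}$ for all $i$. By Lemma \ref{newton} the point $z_i^b$ exists, lies in $\cD_5$, and is within $\eps$ of $z_i$. We claim that $z_i^b\in\Gamma$. This holds for $z_0^b=z_0$.

Suppose that it holds for $i$. Then the whole disc $z_i^b(s)$ of Lemma \ref{large} lies in $\Gamma$. Let $s=\rho\xi/8$ be the parameter chosen in step (3), and let $s'$ be the difference between the first coordinates of $z_{i+1}$ and $z_i$. Then $|s'-s|\le\beta<\rho/8$. The branch $z_i(\cdot)$ is $M^8$-Lipschitz by Lemma \ref{small}, and therefore
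$$\|z_i^b(s')-z_{i+1}\|\le M^{-5}+M^8\beta+\beta\le M^{-4}.$$
These two points have the same first coordinate. The uniqueness in Lemma \ref{newton} gives $z_{i+1}^b=z_i^b(s')\in\Gamma$.

For the last index $i$ the point $\hat z=z_i^b$ has norm at least $R-1\ge R/2$. \qed

\subsection{Proof of Theorem \ref{main1} (2)}
We apply Proposition \ref{escape} to
$$G(t,y)=t^{eL+1}\,\Big(g(y/t^e),\ \ t\,f(y/t^e)-f(x_0)\Big),\qquad z_0=(1,x_0).$$
This is a polynomial map whose size is polynomial in $L$ and $e$. It is divisible by $t$, and hence so is $\Delta$. We have $G(z_0)=0$, and $J(z_0)=\dd(g,f)(x_0)$ is invertible. Choose a power of two $R$, with polynomially bounded logarithm, such that
$$R\ge\max\big\{\|z_0\|,\ 2/|\Delta(z_0)|,\ 4(1+\|f(x_0)\|/\eps)^e\big\}.$$

Let $(t,y)\in\Gamma$. Then $t\ne0$, and $x=y/t^e$ satisfies $g(x)=0$ and $f(x)=f(x_0)/t$. The first $c$ rows of $J$ are a multiple of $\dd g(x)$, so $\dd g(x)$ has rank $c$. Since $\Gamma$ is connected, $x$ lies in the connected component of the manifold $\{g=0,\ \operatorname{rank}\dd g=c\}$ through $x_0$. This component is contained in $X$.

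At the point $\hat z=(t,y)$ we have $\max\{|t|,\|y\|\}\ge R/4\ge1$. Hence
$$|t|\,(1+\|x\|)^{1/e}\ge\max\{|t|,\|y\|^{1/e}\}\ge(R/4)^{1/e}\ge\|f(x_0)\|/\eps,$$
which is the required bound on $\|f(x)\|$.

It remains to approximate $x$. The polynomial $\Delta/t$ is bounded on the ball of radius $5R$ by a number with polynomially many bits, and $|\Delta(\hat z)|\ge1/(5R)$. So $\log(1/|t|)$ has a polynomial upper bound that does not depend on the accuracy requested in Proposition \ref{escape}. Polynomially many digits of $\hat z$ therefore determine $x$ and $f(x)$ to within $\eps$. \qed

\subsection{Proof of Theorem \ref{main1} (1)}
By linear algebra we find a coordinate projection $\pi:\C^n\to\C^{n-c}$ such that $\dd(g,\pi)(x_0)$ is invertible. Then $\det\dd(g,f+\delta\pi)(x_0)$ is a nonzero polynomial in $\delta$ of degree at most $n$. So it is nonzero for some $\delta=j\eps/(2n)$ with $0\le j\le n$. Apply part (2) to $f+\delta\pi$, with $e=1$ and accuracy $\eps/2$. Since $\|\delta\pi\|\le\eps/2$, the three required inequalities hold for $f$. \qed

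\medskip
For $X=\C^n$ we will use that the computed point itself satisfies
\begin{equation}\label{rational}
\|f(x')\|\le3\eps\,(1+\|x'\|).
\end{equation}

\section{Pole placement}\label{sec:poles}
To deduce Theorem \ref{main2} from \eqref{rational} we must bound $\|K\|$ by a multiple of $\|\chi_K\|$. For this we need an upper bound on the distance from a matrix pencil to the singular pencils, a quantity studied in \cite{BHM}. Any exponent that is inverse polynomial in $n$ will do.

\begin{lemma}\label{pencil}
Let $E,F$ be $n\times n$ matrices of norm at most $1$, and suppose that $|\det(sE-F)|\le\delta$ for $|s|=1$. There are $E',F'$ with $\det(sE'-F')\equiv0$ and
$$\|E'-E\|,\ \|F'-F\|\le9n^3\delta^{1/n^2}.$$
\end{lemma}
\begin{proof}
We may assume $0<\delta<1$. Put $\tau=\delta^{1/n^2}$. We first find an approximate polynomial kernel vector.

Let $d_j$ be the largest modulus of a $j\times j$ minor of $sE-F$ on the unit circle, with $d_0=1$. There is a first $j<n$ with $d_{j+1}\le\tau^nd_j$, and then $d_j>0$. Add one column to a submatrix that attains $d_j$. Let $v(s)$ be the vector of signed maximal minors of the resulting $j\times(j+1)$ matrix, padded with zeros. Each entry of $(sE-F)v(s)$ is zero or, up to sign, a minor of order $j+1$. Since $\deg v<n$, the coefficient norms satisfy $\|v\|\ge d_j/\sqrt n$ and $\|(sE-F)v\|\le\sqrt n\,d_{j+1}$.

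Let $V$ be the $n\times n$ matrix whose columns are the coefficients of $v/\|v\|$. With the $n\times(n+1)$ matrices $S_+=(0\ \ I)$ and $S_-=(I\ \ 0)$ we have
$$\|V\|_F=1,\qquad\|EVS_+-FVS_-\|\le n\tau^n .$$
Let $\sigma_1,\dots,\sigma_n$ be the singular values of $V$, put $\sigma_{n+1}=0$, and let $r$ be the first index with $\sigma_{r+1}\le\tau\sigma_r$. Then $\sigma_r\ge\tau^{n-1}/\sqrt n$. Truncate the singular value decomposition of $V$ to $U\Theta Q$, where $\Theta=\operatorname{diag}(\sigma_1,\dots,\sigma_r)$ and $U^*U=QQ^*=I_r$. Put $Y=EU\Theta$, $Z=FU\Theta$ and $Q_\pm=QS_\pm$. Then
\begin{equation}\label{YZ}
\|YQ_+-ZQ_-\|\le n\tau^n+2\sigma_{r+1}\le\gamma\sigma_r,\qquad\gamma:=3n^{3/2}\tau .
\end{equation}

Next we show that $Y$ is close to a matrix of smaller rank. The orthogonal projections $P_\pm=Q_\pm^*Q_\pm$ have rank $r$. The diagonal of $P_+$ is that of $P_-$ shifted by one place. For $D=\operatorname{diag}(0,1,\dots,n)$ this gives
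$$r=\tr D(P_+-P_-)\le n\cdot2r\,\|P_+-P_-\|.$$
As the ranks are equal, $\|Q_+(I-P_-)\|=\|P_+-P_-\|\ge1/(2n)$. Multiplying \eqref{YZ} on the right by $I-P_-$, we find a unit vector $w\in\C^r$ with $\|Yw\|\le2n\gamma\sigma_r$. Multiplying it by $Q_-^*$ gives $\|YQ_+Q_-^*-Z\|\le\gamma\sigma_r$.

Put $Y'=Y(I-ww^*)$ and $Z'=Y'Q_+Q_-^*$. They differ from $Y$ and $Z$ by at most $3n\gamma\sigma_r$. So
$$E'=E+(Y'-Y)\Theta^{-1}U^*,\qquad F'=F+(Z'-Z)\Theta^{-1}U^*$$
differ from $E$ and $F$ by at most $3n\gamma\le9n^3\tau$. Both map the $r$-dimensional range of $U$ into the range of $Y'$, whose dimension is less than $r$. Hence $sE'-F'$ is singular for every $s$.
\end{proof}

\begin{prop}\label{proper}
Let $(A,B,C)$ be a nondegenerate plant with $n=mp$, and let $\Lambda=1+\|(A,B,C)\|$. For every gain $K$,
$$\|K\|\le\kappa\,\|\chi_K\|,\qquad\text{where}\quad\kappa=2n\,\eta^{-n}\big(54n^4\Lambda^2/\eta\big)^{n^2}.$$
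\end{prop}
\begin{proof}
Let $W$ have orthonormal columns, and put $\delta=\|\chi_W\|$. It suffices to prove $\delta\ge1/\kappa$. Indeed, for $W=\binom IK(I+K^*K)^{-1/2}$ we have $\|\chi_K\|=\det(I+K^*K)^{1/2}\,\delta\ge\|K\|\,\delta$.

Write the matrix in \eqref{chiW} as $(sE-F\ \ \ H)$, where
$$E=\binom I0,\qquad F=\binom AC,\qquad H=\binom{-BW_2}{W_1}.$$
A plant with $Bv=0$ for some $v\neq0$ is degenerate, as one sees by taking $\binom0v$ as a column of the test matrix. Hence our $B$ has $\sigma_m(B)\ge\eta$, and so $\vol H\ge\eta^p\ge\eta^n$. Let $\Pi$ be an $n\times(n+p)$ matrix with orthonormal rows and $\Pi H=0$. For $|s|=1$,
$$|\det\Pi(sE-F)|=|\chi_W(s)|/\vol H\le2n\delta\eta^{-n}.$$
Apply Lemma \ref{pencil} to $\Pi E/\Lambda$ and $\Pi F/\Lambda$, and lift the perturbations by $\Lambda\Pi^*$. We obtain $E',F'$ with $\det(sE'-F'\ \ \ H)\equiv0$ that differ from $E,F$ by at most
$$\theta=9n^3\Lambda\,(2n\delta\eta^{-n})^{1/n^2}.$$

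Suppose that $\theta\le\frac12$. The square matrix $P=\big(E'\ \ \binom0I\big)$ satisfies $\|P-I\|\le\theta$. Define $\binom{A'}{C'}=P^{-1}F'$ and $\binom{B'}{D'}=P^{-1}\binom B0$. Then
$$P^{-1}(sE'-F'\ \ \ H)=\begin{pmatrix}sI-A'&-B'W_2\\-C'&W_1-D'W_2\end{pmatrix}.$$
The matrix $\binom{W_1-D'W_2}{W_2}$ has rank $p$, so $(A',B',C')\in\Sigma$. In operator norm, $P^{-1}F'$ differs from $F$ by at most $4\Lambda\theta$, and $B'$ from $B$ by at most $2\Lambda\theta$. Therefore $\eta\le6n\Lambda\theta$. This inequality is trivial for $\theta>\frac12$. Solving it for $\delta$ gives $\delta\ge1/\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{main2} (1)}
Let $f:\C^{m\times p}\to\C^n$ send $K$ to the $n$ lower coefficients of $\chi_K-\varphi$. Its size is polynomial in the input length, and it can be evaluated in polynomial time. Apply Theorem \ref{main1} (1) with accuracy $\eps'$. By \eqref{rational} and Proposition \ref{proper}, the output $K$ satisfies
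$$\|f(K)\|\le3\eps'(1+\|K\|)\le3\eps'\big(1+\kappa\|\varphi\|+\kappa\|f(K)\|\big).$$
If $\eps'\le\eps/(6+6\kappa\|\varphi\|)$, then $3\eps'\kappa\le\frac12$, because $\|\varphi\|\ge1$. It follows that $\|f(K)\|\le\eps$.

We try $\eps'=2^{-2},2^{-4},2^{-8},\dots$ until this inequality holds. Since $\log\kappa=O(n^2\log(2n\Lambda/\eta))$, the total running time is as claimed. \qed

\subsection{Proof of Theorem \ref{main2} (2)}
We bound the probability of being near $\Sigma$ by the volume of $\Sigma$, and this volume by counting intersections with lines. This method is classical in the study of condition numbers; see \cite{Dem}, and \cite{Bur} for the condition of linear sections. We need a version for real points near a complex hypersurface.

\begin{lemma}\label{tube}
Let $Z\subset\C^\nu$ be the zero set of a nonzero polynomial of degree at most $d$, and let $x$ be uniform in $[-\sigma,\sigma]^\nu$. Then, for all $\tau>0$,
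$$\Prob\{\dist(x,Z)\le\tau\}\le\nu!\,16^\nu\,d\,\tau/\sigma .$$
\end{lemma}
\begin{proof}
We may assume $\tau\le\sigma$. Let $|\cdot|$ denote $(2\nu-2)$-dimensional volume. We use two standard facts \cite{Chi}. By Wirtinger's formula, the volume of a Borel subset of $Z$ is the sum of the volumes of its projections to the $\nu$ coordinate hyperplanes, counted with multiplicity. By Lelong's inequality, the part of $Z$ in a ball of radius $\tau$ centered on $Z$ has volume at least $\pi^{\nu-1}\tau^{2\nu-2}/(\nu-1)!$.

The balls $B(x,2\tau)\subset\C^\nu$, for $x$ in the cube, lie in a product $\Omega$ of $\nu$ rectangles of area at most $24\sigma\tau$. Almost every line in a coordinate direction meets $Z$ in at most $d$ points. So $|Z\cap\Omega|\le\nu d(24\sigma\tau)^{\nu-1}$. A given point lies in $B(x,2\tau)$ with probability at most $(2\tau/\sigma)^\nu$. By Fubini's theorem,
$$\Prob\{\dist(x,Z)\le\tau\}\,\frac{\pi^{\nu-1}\tau^{2\nu-2}}{(\nu-1)!}\le\mathbb E\,|Z\cap B(x,2\tau)|\le\nu d\,(24\sigma\tau)^{\nu-1}\Big(\frac{2\tau}\sigma\Big)^{\nu}.$$
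The claim follows because $48/\pi<16$.
\end{proof}

By Laplace expansion, the $n+1$ coefficients of $\chi_W$ are linear forms in the Pl\"ucker coordinates of $W$. The coefficients of these forms are polynomials of degree at most $2n$ in the plant. The Grassmannian has dimension $n$ and degree $d(m,p)\le n!$. So the forms have a common zero on it if and only if its Chow form vanishes at them, and the Chow form has degree $d(m,p)$ in each of them \cite[Chapter 3]{GKZ}.

Thus $\Sigma$ is the zero set of a polynomial of degree at most $2n\,(n+1)!$. This polynomial is not zero, because for $n\ge mp$ the generic plant is nondegenerate \cite{BB}. The space of plants has dimension $\nu\le3n^2$. Applying Lemma \ref{tube} to a translate of $\Sigma$ proves the assertion for $\tau<1$, and it is trivial for $\tau\ge1$. \qed

\begin{rem}
For most targets the computed gain is also close to an exact one. The map $K\mapsto\chi_K$ is proper by Proposition \ref{proper}. Suppose that $\varphi$ has distance at least $r$ from its critical values, where $\eps<r\le1$. Over the open ball of radius $r$ around $\varphi$ the map is a covering, and its inverse branches are bounded by $\kappa(\|\varphi\|+1)$. By the Schwarz lemma there is an exact solution within $2\kappa(\|\varphi\|+1)\eps/r$ of $K$. The critical values lie on a hypersurface of degree at most $n^{n+1}$, by B\'ezout's theorem. So Lemma \ref{tube} bounds $\log(1/r)$ polynomially, with high probability, for a randomly perturbed target.
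\end{rem}

\section{Linear sections}\label{sec:sections}

\subsection{Proof of Theorem \ref{main3}}
The codimension of $U$ is at most $n-c-1$. Take a rational orthogonal basis of $U^\perp$ whose vectors have norm at least $1$. Padding with zeros, we get a linear map $\ell:\C^n\to\C^{n-c-1}$ with $\dist(x,U)\le\|\ell(x)\|$ for all $x$. Apply Theorem \ref{main1} (1) with accuracy $\eps'=\eps/16$ to
$$f(x)=(\ell(x),1).$$
The last component forces $1\le\eps'(1+\|x\|)$, so $\|x\|\ge15$. The other components give $\dist(x,U)\le2\eps'\|x\|$. Let $u$ be the orthogonal projection of $x'$ to $U$. It is rational, and $\|u-x\|\le3\eps'\|x\|$. Hence $\|u\|\ge\|x\|/2>0$ and $\dist(u,X)\le6\eps'\|u\|\le\eps\|u\|$. \qed

\subsection{Proof of Corollary \ref{lowrank}}
Let $x_0=\left(\begin{smallmatrix}I_r&0\\0&0\end{smallmatrix}\right)$. For $i,j>r$ let $g_{ij}$ be the minor with rows $1,\dots,r,i$ and columns $1,\dots,r,j$. Its differential at $x_0$ is the $(i,j)$-th coordinate, so these $(a-r)(b-r)$ differentials are independent. Near $x_0$ the $g_{ij}$ vanish exactly on the matrices of rank $r$. The variety of matrices of rank at most $r$ is irreducible, so it equals $X$. Theorem \ref{main3} applies, and $\sigma_{r+1}(u)\le\dist(u,X)$.

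For symmetric matrices we use the minors with $i\le j$, and the entries on and above the diagonal as coordinates. This changes norms by at most a factor $\sqrt2$, so accuracy $\eps/2$ suffices. \qed

\subsection{Proof of Proposition \ref{schubert}}
Represent the given subspaces by matrices $V_1,\dots,V_{mp}$ with Gaussian integer entries, so that $\vol V_j\ge1$. For $K\in\C^{m\times p}$ put $W=\binom IK$ and $f_j(K)=\det(W\ \ V_j)$. If $\theta_1,\dots,\theta_{\min\{m,p\}}$ are the principal angles between the column spaces of $W$ and $V_j$, then
$$|f_j(K)|=\vol W\cdot\vol V_j\cdot\prod_l\sin\theta_l\ \ge\ \frac{1+\|K\|}{\sqrt2}\,\prod_l\sin\theta_l .$$
Apply Theorem \ref{main1} (1) to $f=(f_1,\dots,f_{mp})$ with accuracy $\eps^p/8$. By \eqref{rational}, the product of the sines is at most $\eps^p$ for every $j$. It has at most $p$ factors, so the smallest of them is at most $\eps$. \qed

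\end{document}
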